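\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\kk{\Bbbk}
\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\X{\mathcal{X}}
\def\G{\Gamma}
\def\Gbar{\overline{\Gamma}}
\def\Khat{\widehat{K}}
\def\PGL{{\rm PGL}}
\def\SL{{\rm SL}}
\def\SU{{\rm SU}}
\def\Nrd{\mathop{\rm Nrd}\nolimits}
\def\Trd{\mathop{\rm Trd}\nolimits}
\def\covol{\mathop{\rm covol}\nolimits}
\def\iso{\cong}
\def\sset{\subseteq}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\title[Fake projective planes in characteristic 2]{Infinitely many fake projective planes in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

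\begin{abstract}
We construct a non-isotrivial family of fake projective planes in
characteristic~$2$ and give short equations for it. So there are
infinitely many fake projective planes over $\overline{\F}_2$. All but
finitely many of ours have $p_g=0$ and do not lift to
characteristic~$0$. We also show that $\F_2((\pi))$ is the only local
field of positive characteristic that uniformizes a fake projective
plane, and that $p$-adic uniformizations exist exactly for $p=2$, $3$
and~$5$.
\end{abstract}

\maketitle

A fake projective plane is a smooth projective surface, other than
$\P^2$, whose Betti numbers are $1,0,1,0,1$. Mumford \cite{Mumford}
found the first one by dividing Drinfeld's upper half plane $\Omega$ by
a lattice in $\PGL_3(\Q_2)$. Over $\C$ every such surface is a ball
quotient, by Yau's theorem \cite{Yau}, and is therefore rigid. As
Mumford observed, it follows that there are only finitely many. Their
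classification is the subject of \cite{PY} and \cite{CS-enumeration}.

We show that rigidity and finiteness both fail in characteristic~$2$,
where the Betti numbers are the $\ell$-adic ones. We construct a smooth
projective family of fake projective planes $X_\theta$ over
$\P^1_{\F_2}-\{0,1,\infty\}$, in which each isomorphism class occurs
only finitely often (theorem~\ref{thm-family}). In particular there are
infinitely many fake projective planes over $\overline{\F}_2$, and there
is one defined over $\F_4$. With finitely many exceptions, $X_\theta$
has $p_g=h^1(\O)=0$, just like a complex fake plane, and yet does not
lift to characteristic~$0$.

These surfaces can be written down. Take invertible variables $w_k$,
$m_k$, $y_k$ indexed by $k\in\Z/3$, with $w_k^3+w_k+1$ also invertible,
and let $S_\theta$ be the surface
\begin{equation}
\label{eq-surface}
\tag{$*$}
\begin{gathered}
w_{k+1}(1+w_k)=1,\qquad m_0m_1m_2=1,\qquad y_0y_1y_2=\theta,\\
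(w_k^3+w_k+1)\,m_{k+2}\,y_{k+1}=\bigl(w_k^3+m_k+w_k/m_{k+1}\bigr)\,y_k^2 .
\end{gathered}
\end{equation}
{\it For every $\theta\neq0,1$, the quotient of $S_\theta$ by the cyclic
shift $k\mapsto k+1$ is birational to the fake projective plane
$X_\theta$} (theorem~\ref{thm-equations}). The proof needs no machine
computation.

The starting point is the work of Allcock and Kato
\cite{AK-densest,AK-plane}. They showed that the densest lattices in
$\PGL_3(\Q_2)$ have covolume $1/21$, and found that a subgroup of one of
them yields a fake plane even though it has torsion. We apply their
idea to a lattice of covolume $1/21$ in $\PGL_3(\F_2((\pi)))$. Here
torsion is what lets us achieve $p_g=0$. Allcock and Kato also raised
the possibility of $p$-adic uniformizations of fake planes with $p>2$.
We settle this in section~\ref{sec-other-fields}: they exist for $p=3$
and $5$ and for no larger prime. In the same section we show that no
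local field of positive characteristic works except $\F_2((\pi))$. So
our method cannot give families in odd characteristic, and we do not
know whether any exist.

Several of the ingredients have a history. The lattice of covolume
$1/21$ comes from the work of Cartwright, Mantero, Steger and Zappa
\cite{CMSZ,CS-family} on groups acting simply transitively on the
vertices of buildings. Ishida and Kato \cite{IK} used the $2$-adic groups
from \cite{CMSZ} to make fake planes in characteristic~$0$. Mumford's
construction applies just as directly to a torsion-free group from
\cite{CMSZ} in characteristic~$2$. For the one in our lattice the result
has $h^1(\O)\neq0$; see the remarks in section~\ref{sec-lattice}. The
closest earlier results we know are the fake quadrics constructed by
uniformization in characteristic~$3$ by Stix and Vdovina \cite{SV} and in
characteristic~$2$ by Rungtanapirom \cite{Rungtanapirom}.

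Our family is a quotient of one of the moduli spaces of $\D$-elliptic
sheaves introduced by Laumon, Rapoport and Stuhler \cite{LRS}. The
equations come from refactoring products of two-term skew polynomials,
a device familiar from the ``whirls'' of Lam and Pylyavskyy \cite{LP}.
Forgetting the $y_k$ displays $S_\theta$ as a $7$-fold cyclic cover of a
surface fibered in plane cubics. This recalls Keum's construction
\cite{Keum} of a complex fake plane from Ishida's elliptic surface
\cite{Ishida}. Equations for a complex fake plane were first found by
Borisov and Keum \cite{BK}, by computer, and more have been found since
(see for example \cite{BM}). They are far longer than \eqref{eq-surface}.

\section{Uniformization by lattices with torsion}
\label{sec-uniformization}

In this section $K$ is any nonarchimedean local field, with ring of
integers $\O_K$ and residue field $\F_q$, and $\Khat$ is the completion
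of its algebraic closure. We write $\B$ for the building of $\PGL_3(K)$.
Its vertices are the $\O_K$-lattices in $K^3$ up to scaling, and they
fall into three types. The $\Khat$-points of $\Omega$ are the lines in
$\Khat^3$ that lie in no plane defined over $K$. The covolume
$\covol\G$ of a lattice $\G\sset\PGL_3(K)$ is the sum of $1/|\G_v|$, where
$v$ runs over representatives for the $\G$-orbits of vertices.

We need the following facts, due to Mustafin, Kurihara and Mumford
\cite{Mustafin,Kurihara,Mumford}. Suppose $\G$ is cocompact and
torsion-free. Then $\G\backslash\Omega$ is a smooth projective surface
$X_\G$ with ample canonical bundle and
\begin{equation}
\label{eq-chern}
c_1^2=3c_2=3(q-1)^2(q+1)\covol\G .
\end{equation}
If $K$ has characteristic $0$ then $h^1(\O)=0$. The surface is the
generic fiber of a flat projective $\O_K$-scheme on which the normalizer
of $\G$ acts. If $\G\backslash\B$ is a simplicial complex, then this
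model is strictly semistable with dual complex $\G\backslash\B$. The
components of its closed fiber are blowups of $\P^2$ at its
$\F_q$-points, and the double curves are projective lines.

Call an element of $\PGL_3(K)$ elliptic if it has finite order and a
matrix representing it has irreducible characteristic polynomial over~$K$.

\begin{lemma}
\label{lem-free}
A cocompact lattice $\G$ acts freely on $\Omega$ if and only if it has
no elliptic elements. In that case $X_\G=\G\backslash\Omega$ is a smooth
projective surface with ample canonical bundle, and \eqref{eq-chern}
holds.
\end{lemma}

\begin{proof}
The $\G$-stabilizer of a point of $\Omega$ is finite, because it fixes a
point of $\B$. Suppose a nonscalar matrix $g$ fixes $z\in\Omega$, and
let $f$ be the minimal polynomial over $K$ of the eigenvalue. The kernel
of $f(g)$ is defined over $K$ and contains $z$, so $f(g)=0$. Then $K[g]$
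is a field acting on $K^3$, so $f$ has degree~$3$. Conversely, suppose
$g$ has irreducible characteristic polynomial and $z$ is an eigenline.
The smallest subspace that is defined over $K$ and contains $z$ is
$g$-invariant, hence is the whole space. So $z\in\Omega$.

For the last claim, note that $\G$ is residually finite and has only
finitely many conjugacy classes of finite subgroups. So it has a
torsion-free normal subgroup $\G_0$ of finite index. The finite group
$\G/\G_0$ acts freely on $X_{\G_0}$, and Chern numbers and covolume are
both multiplicative in coverings.
\end{proof}

\begin{lemma}
\label{lem-irregularity}
Suppose a cocompact lattice $\G$ acts freely on $\Omega$, and $\G_0$ is a
torsion-free normal subgroup of finite index prime to $q$. Suppose also
that $\Delta=\G_0\backslash\B$ is a simplicial complex. Then
$$
h^1(X_\G,\O)\leq\dim H^1(\Delta,\F_q)^{\G}.
$$
\end{lemma}

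\begin{proof}
Resolve the structure sheaf of the closed fiber of the model of
$X_{\G_0}$ by those of its components, double curves and triple points.
Each of these has $H^0(\O)=\F_q$ and no higher cohomology. So the
cohomology of $\O$ on the closed fiber is $H^*(\Delta,\F_q)$,
equivariantly. Since $|\G/\G_0|$ is invertible in $\O_K$, the invariants
form a direct summand of the perfect complex computing the cohomology of
$\O$ on the model. Apply semicontinuity to this summand.
\end{proof}

\section{A lattice in $\PGL_3(\F_2((\pi)))$}
\label{sec-lattice}

In this section we construct a single fake plane, and show that it
cannot be defined over $\overline{\F}_2$. It will be the generic member
of our family.

Let $R=\F_8[\tau,\tau^{-1}]$ be the skew Laurent polynomial ring with
$\tau a=a^2\tau$ for $a\in\F_8$. Its center is $\F_2[t,t^{-1}]$ where
$t=\tau^3$, and its units are the monomials $a\tau^j$ with $a\neq0$. It
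is a Euclidean domain on both sides. Its ring of fractions $D$ is a cubic
division algebra over $\F_2(t)$, ramified just at $t=0$ and $t=\infty$.
We set $\pi=1+t$ and $K=\F_2((\pi))$. Since $R$ is an Azumaya algebra
over its center, we may identify $R\otimes\O_K$ with $M_3(\O_K)$. Define
$$
\Gbar=R[1/\pi]^*/\hbox{center}\ \sset\ \PGL_3(K).
$$
It contains $R^*/\langle t\rangle$, which is the Frobenius group $F_{21}$
of order~$21$. It also contains the seven elements $b_a=1+a\tau$ with
$a\in\F_8^*$, each of which has reduced norm $\pi$. Write $o$ for the
vertex corresponding to $\O_K^3$, and fix $\zeta\in\F_8$ with
$\zeta^3=\zeta+1$.

\begin{lemma}
\label{lem-Gbar}
$\Gbar$ acts transitively on the vertices of $\B$, and the stabilizer of
$o$ is $F_{21}$. So $\Gbar$ is a cocompact lattice of covolume $1/21$.
The triangles containing $o$ are the $\{o,\,b_ao,\,b_ab_{a'}o\}$ with
$a'/a\in\{\zeta,\zeta^2,\zeta^4\}$.
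\end{lemma}

\begin{proof}
The sublattices of $\O_K^3$ correspond to the right ideals of $R$ that
contain a power of $\pi$. These are all principal, which gives
transitivity. An element of $R[1/\pi]^*$ fixing $o$ is a power of $\pi$
times a unit of $R$, which gives the stabilizer. The sublattices of
index~$2$ correspond to the ideals $b_aR$. So the triangles containing
$o$ correspond to the factorizations $\pi=b_ab_{a'}b_{a''}$. Comparing
coefficients, such a factorization amounts to $a''=a+a'$ and
$aa'^2=a''^3$. Writing $a'=\beta a$, these say that $\beta^3+\beta+1=0$.
\end{proof}

Taking the lowest or the highest term of an element of $R$ is
multiplicative. This gives homomorphisms
$\lambda_0,\lambda_\infty\colon R[1/\pi]^*\to R^*$. They are jointly
surjective onto $R^*\times R^*$, since the image contains the diagonal
and all the pairs $(1,a\tau)$. They carry the center into
$\langle t\rangle$, so they induce a surjection
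$$
\lambda=(\lambda_0,\lambda_\infty)\colon\Gbar\to F_{21}\times F_{21}.
$$
The $\pi$-adic valuation of $\Nrd\gamma$ is the difference between the
exponents of $\tau$ in $\lambda_\infty(\gamma)$ and $\lambda_0(\gamma)$.
So $\gamma$ preserves the types of vertices exactly when these exponents
agree modulo~$3$.

Let $\G_0$ be the kernel of $\lambda$. Let
$$
H_7=\{(a,a^{-1})\mid a\in\F_8^*\},\qquad
H=H_7\rtimes\langle(\tau,\tau)\rangle,\qquad
\G=\lambda^{-1}(H).
$$
Then $H$ has order~$21$, so $\G$ has index $21$ in $\Gbar$ and
covolume~$1$. It preserves types. It has torsion, since it contains
$\tau$.

\begin{lemma}
\label{lem-complex}
$\G_0$ is torsion-free, and $\Delta=\G_0\backslash\B$ is the following
simplicial complex. The vertices of each of the three types are indexed
by $\Z/7$. Any two vertices of different types are joined by an edge.
Vertices $n_0,n_1,n_2$ of types $0,1,2$ span a triangle if and only if
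$n_0+n_1+n_2\in\{1,2,4\}$. The group $H_7$ acts on $(n_0,n_1,n_2)$ by
adding multiples of $(1,3,3)$.
\end{lemma}

\begin{proof}
A finite type-preserving group fixes a vertex. Since $\G_0$ is normal and
meets $F_{21}$ trivially, it is therefore torsion-free. Label the vertex
$\gamma o$ by $\lambda_\infty(\gamma)\lambda_0(\gamma)^{-1}$. This
identifies the vertex set of $\Delta$ with $F_{21}$, on which
$(x,y)\in F_{21}\times F_{21}$ acts by $g\mapsto ygx^{-1}$. The vertices
of type $j$ are the $\zeta^{x}\tau^j$.

Every vertex of $\B$ is $\gamma o$ for some $\gamma$ with
$\lambda_0(\gamma)=1$. If its label is $g$, then its seven neighbors
$\gamma b_ao$ have labels $ga\tau$. These are the seven vertices of the
next type, each occurring once. By lemma~\ref{lem-Gbar}, the triangles at
the vertex $\zeta^{x_0}$ have their other vertices at $\zeta^{x_1}\tau$
and $\zeta^{x_2}\tau^2$, where
$$
x_1=x_0+i,\qquad x_2=x_1+2(i+d),\qquad i\in\Z/7,\quad d\in\{1,2,4\}.
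$$
So triangles are determined by their vertices, and the condition is
$2x_0+4x_1+x_2\in\{1,2,4\}$. Put $(n_0,n_1,n_2)=(2x_0,4x_1,x_2)$.
Finally, $(\zeta^k,\zeta^{-k})$ subtracts $(1+2^j)k$ from $x_j$. So it
adds $-k(4,5,5)=3k(1,3,3)$ to $(n_0,n_1,n_2)$.
\end{proof}

\begin{theorem}
\label{thm-generic}
$\G$ acts freely on $\Omega$, and $X_\G$ is a fake projective plane with
ample canonical bundle, $c_1^2=9$ and $p_g=h^1(\O)=0$. The surface
$X_\G\otimes\Khat$ is not isomorphic to the base change of any surface
over $\overline{\F}_2$.
\end{theorem}

\begin{proof}
A nontrivial element of $\G$ of finite order fixes a vertex, so it is
$\Gbar$-conjugate into $F_{21}$ and has order $3$ or $7$. If the order
were $7$, its image in $H$ would be a nontrivial element of $H_7$. But
these fix no vertex of $\Delta$, by lemma~\ref{lem-complex}. If the order
is $3$, then the element is conjugate to $\tau^{\pm1}$. The
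characteristic polynomial $T^3-t$ of $\tau$ has a root in $K$, by
Hensel's lemma. So $\G$ has no elliptic elements. By
lemma~\ref{lem-free}, $X_\G$ is smooth and projective with $c_1^2=9$ and
$c_2=3$. Noether's formula gives $\chi(\O)=1$.

Next we show that $H^1(\Delta,\F_2)^{H_7}=0$. Since $H_7$ has odd order,
it is enough to consider invariant cocycles. An invariant $1$-cochain
takes values
$$
f(n_1-3n_0),\qquad g(n_2-3n_0),\qquad h(n_1-n_2)
$$
on the three kinds of edge, for some functions $f,g,h\colon\Z/7\to\F_2$.
Every triangle is equivalent to one of the form $(0,u,d-u)$. So the
cocycle condition is
$$
f(u)+g(d-u)+h(2u-d)=0\qquad\hbox{for all $u\in\Z/7$, $d\in\{1,2,4\}$.}
$$
Expand $f(u)=\sum_{n\in\Z/7}f_n\zeta^{nu}$ with $f_n\in\F_8$, and
similarly for $g$ and $h$. The coefficient of $\zeta^{nu}$ in the cocycle
condition is
$$
f_n+h_{4n}z+g_{-n}z^2,\qquad\hbox{where $z=\zeta^{-4nd}$.}
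$$
If $n\neq0$, then the three values of $d$ give three distinct roots of
this polynomial, so its coefficients vanish. Therefore $f$, $g$ and $h$
are constants with sum~$0$. Such a cocycle is the coboundary of a
function of the vertex type.

Now lemma~\ref{lem-irregularity} gives $h^1(\O)=0$, and then $p_g=0$
because $\chi(\O)=1$. Since $b_1\leq2h^1(\O)$ we have $b_1=b_3=0$, and
then $c_2=3$ forces $b_2=1$. So $X_\G$ is a fake projective plane.

Finally, suppose $X_\G\otimes\Khat$ were defined over $\overline{\F}_2$.
Finite \'etale covers of a proper variety are unchanged by extension of
algebraically closed fields, so the same would hold for
$Y=X_{\G_0}\otimes\Khat$. Then $Y$ would have a smooth proper model over
the valuation ring of $\Khat$. By \cite[\S5]{Berkovich}, the Berkovich
space of $Y$ has the homotopy type of the dual complex of any proper
model obtained by base change from a strictly semistable one. So it
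would be both contractible and homotopy equivalent to $\Delta$. This is
absurd, because $\Delta$ has Euler characteristic $21-147+147=21$.
\end{proof}

\begin{remarks}
The inverse transpose gives a second action of $\Gbar$ on $\Omega$. It
has the same elliptic elements and the same quotient complexes, so
theorem~\ref{thm-generic} holds for either action.

The kernel of $\lambda_0$ is a torsion-free subgroup of $\Gbar$ acting
simply transitively on vertices. It is one of the groups of \cite{CMSZ},
and it also gives a surface with $c_1^2=9$ and $c_2=3$. However, the
coefficient of $\tau$ in the expansion $1+a\tau+\cdots$ maps this group
onto the additive group of $\F_8$. So that surface has a connected
\'etale $(\Z/2)^3$-cover, and $h^1(\O)\geq3$. This is why we prefer a
group with torsion.
\end{remarks}

\section{The family and its equations}
\label{sec-family}

In this section we spread $X_\G$ out over
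$T=\P^1_{\F_2}-\{0,1,\infty\}$ and find equations for the fibers. Both
steps use a modular interpretation, which we now recall from \cite{LRS}.

Let $\D$ be the sheaf of maximal orders in $D$, over the $t$-line $\P^1$,
that equals $\F_8[\tau]$ away from $\infty$ and $\F_8[\tau^{-1}]$ away
from $0$. Let $S$ be a scheme with a map $\theta\colon S\to T$, and let
$\sigma$ be its Frobenius. A $\D$-elliptic sheaf over $S$, with pole at
$t=1$, is a sequence $(E_i)_{i\in\Z}$ of right $\D$-modules on
$\P^1\times S$, locally free of rank~$9$ over $\O$. It is equipped with
injective $\D$-linear maps
$$
J_i\colon E_i\to E_{i+1},\qquad \Phi_i\colon\sigma^*E_i\to E_{i+1},
\qquad\hbox{satisfying}\quad J_{i+1}\Phi_i=\Phi_{i+1}\,\sigma^*\!J_i .
$$
One requires that $J_{i+2}J_{i+1}J_i$ identify $E_{i+3}$ with the sheaf
obtained from $E_i$ by allowing a simple pole at $t=1$. One also requires
that the cokernels of $J_i$ and $\Phi_i$ be locally free of rank $3$ over
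$S$, and supported on $t=1$ and $t=\theta$ respectively. We regard
sheaves differing by a shift of the index $i$ as the same.

We use two results. First, $\D$-elliptic sheaves with a level structure
along the divisor $I=\{0,\infty\}$ are parameterized by a smooth
projective $T$-scheme $M_I$ of relative dimension~$2$
\cite[\S\S4--6]{LRS}. Second, let $\A'$ be the ring of adeles of
$\F_2(t)$ away from $t=1$, and let $U\sset(D\otimes\A')^*$ be a level
group. Then the fiber of the corresponding moduli space at the point
$\theta=t\in\Khat$ is
\begin{equation}
\label{eq-uniformization}
D^*\backslash\bigl(\Omega\times(D\otimes\A')^*/U\bigr),
\end{equation}
compatibly with Hecke operators \cite[\S4.4]{Blum-Stuhler}. Which of the
two actions of $D^*$ on $\Omega$ appears here is a matter of convention,
and by the remarks above it makes no difference to us.

We want a little less than a full level structure. By a marking we mean
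generators $e_0$ of $E_0/E_0\tau$ at $t=0$ and $e_\infty$ of
$E_0/E_0\tau^{-1}$ at $t=\infty$, as $\O_S\otimes\F_8$-modules, each
satisfying $\Phi_0(\sigma^*e)=J_0(e)$. The corresponding group $U$
consists of the units of $\D$ that are congruent to $1$ modulo $\tau$ at
$0$, and modulo $\tau^{-1}$ at $\infty$. The group
$\F_8^*\times\F_8^*$ acts by multiplying $e_0$ and $e_\infty$. The Hecke
operator of $\tau$ acts too; it twists the $\D$-module structures by
conjugation by $\tau$. Together these give an action of $H$ on marked
$\D$-elliptic sheaves.

\begin{lemma}
\label{lem-moduli}
Marked $\D$-elliptic sheaves are parameterized by a smooth projective
$T$-scheme $M$. Its fiber over $\Khat$ is $X_{\G_0}\otimes\Khat$, with
$H$ acting as $\G/\G_0$. The geometric fibers of $M$ are irreducible
surfaces, and $H$ acts freely on all of them.
\end{lemma}

\begin{proof}
The moduli problem is the quotient of $M_I$ by a finite $2$-group, and we
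must see that this group acts freely. It is enough to show that a
$\D$-elliptic sheaf over an algebraically closed field has no
automorphism $\alpha$ of order~$2$. Let $N_i\sset E_i$ be the kernel of
$\alpha-1$. Each $E_{i+1}/E_i$ is a simple module of dimension~$3$, so
each $N_{i+1}/N_i$ has dimension $0$ or $3$. This dimension is
independent of $i$, because the $\Phi_i$ are isomorphisms near $t=1$. By
periodicity, $N_i$ has rank $0$ or~$9$. Since $(\alpha-1)^2=0$ the rank
is not $0$, so $\alpha=1$.

Because $R$ is a principal ideal domain and
$(\lambda_0,\lambda_\infty)$ maps $R[1/\pi]^*$ onto $R^*\times R^*$, we
have $(D\otimes\A')^*=D^*U$. Also, $D^*\cap U$ maps isomorphically onto
$\G_0$. So \eqref{eq-uniformization} is $\G_0\backslash\Omega$. The Hecke
operator of $\gamma\in R[1/\pi]^*$ acts on it as $\gamma^{-1}$ does, so
the two actions of $H$ agree up to this inversion.

The geometric generic fiber of $M$ is therefore connected, so all the
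geometric fibers are. An element of $H$ has odd order, so its fixed locus
is smooth and proper over $T$. For a nontrivial element this locus misses
the generic fiber by theorem~\ref{thm-generic}, and hence is empty.
\end{proof}

We define $\X=M/H$, and write $X_\theta$ for its fiber at $\theta$. Below,
$\kk$ is any algebraically closed field of characteristic~$2$. To lift a
surface to characteristic~$0$ means to realize it as the closed fiber of
a smooth proper scheme over a discrete valuation ring of
characteristic~$0$, possibly after extending the ground field.

\begin{theorem}
\label{thm-family}
$\X\to T$ is smooth and projective. For every $\theta\in\kk-\{0,1\}$,
$X_\theta$ is a fake projective plane with ample canonical bundle and
$c_1^2=9$, and it is defined over $\F_2(\theta)$. Furthermore,
\begin{enumerate}
\item each isomorphism class occurs for only finitely many $\theta$;
\item $p_g=h^1(\O)=0$ for all but finitely many $\theta$;
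\item only finitely many of the $X_\theta$ lift to characteristic $0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By lemma~\ref{lem-moduli}, $\X$ is smooth and projective over $T$, and
its fiber over $\Khat$ is $X_\G\otimes\Khat$. Betti numbers and
intersection numbers are constant in such a family. So every fiber has
the Betti numbers of $\P^2$, and its canonical class has square $9$ and
positive degree. Since the Picard number is $1$, the canonical class is
ample. Semicontinuity and theorem~\ref{thm-generic} give (2).

The Isom scheme of two families of canonically polarized surfaces has
finite type. So the set of $\theta$ for which $X_\theta$ is isomorphic to
a given surface is constructible in $T_\kk$. If it were infinite, then it
would contain the generic point and also some
$\theta_0\in\overline{\F}_2$. The geometric generic fiber of $\X$ would
then be a base change of $X_{\theta_0}$, contradicting
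theorem~\ref{thm-generic}. This proves (1).

For (3), choose $n$ so that $\omega^n$ is very ample and has no higher
cohomology on every fiber. Then the $X_\theta$ give points of a Hilbert
scheme over $\Z$, acted on by a projective linear group $G$. There are
only finitely many complex fake planes. So those of their $n$-canonical
embeddings that lie in this Hilbert scheme form a set of dimension at
most $\dim G$. Let $Z$ be its closure over $\Z$. Then $Z$ is
$G$-invariant, and its fiber in characteristic $2$ also has dimension at
most $\dim G$. If $X_\theta$ lifts, then so does its $n$-canonical
embedding, and the generic fiber of the lift is a fake plane. So the
orbit of $X_\theta$ lies in $Z$. This orbit has dimension $\dim G$,
because a surface of general type has finite automorphism group. The
fiber of $Z$ contains only finitely many orbits of that dimension. Now
apply (1).
\end{proof}

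\begin{theorem}
\label{thm-equations}
For every $\theta\in\kk-\{0,1\}$, the fake projective plane $X_\theta$ is
birational to the quotient of the surface \eqref{eq-surface} by the
cyclic shift $k\mapsto k+1$.
\end{theorem}

\begin{proof}
We will construct a marked $\D$-elliptic sheaf over a $7$-fold cover of
$S_\theta$, and show that it defines a birational map to $M_\theta$.

Fix an embedding $\F_8\sset\kk$. For a $\kk$-algebra $P$ we identify
$P\otimes\F_8$ with $P^3$, by $p\otimes a\mapsto(pa^{2^k})_{k\in\Z/3}$.
For $p\in P^3$ write $p^+$ for its shift, so $(p^+)_k=p_{k+1}$, and put
$N(p)=p_0p_1p_2$. All other operations are componentwise. Then
$$
\tau p=p^+\tau,\qquad(\sigma p)^+=p^2,\qquad\Nrd(1+p\tau)=1+N(p)t .
$$
On $S_\theta$ we define
$$
u=1+w,\qquad\delta=w^3+w+1=wu^2+1,\qquad\xi=(w^3+m+w/m^+)/\delta .
$$
The equations \eqref{eq-surface} say that $uw^+=1$, $N(m)=1$,
$N(y)=\theta$ and $m^{++}y^+=\xi y^2$. They imply $N(u)=N(w)=1$ and
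$N(\xi)=1/\theta$. We claim that
\begin{equation}
\label{eq-identities}
\xi^++1=u^2m^+(\xi+1)\qquad\hbox{and}\qquad w\xi^+/m^+=\xi+w+m .
\end{equation}
Indeed, $\delta(\xi+1)=u+m+w/m^+$. Shifting this and using $w^+=1/u$,
$u^+=w/u$, $\delta^+=\delta/u^3$ and $1/m^{++}=mm^+$ gives the first
identity. From the first identity we get
$$
w\xi^+/m^++\xi=w/m^++\delta(\xi+1)+1=w+m,
$$
which is the second.

Let $\widetilde S$ be the cover of $S_\theta$ obtained by adjoining an
invertible $c$ with $\sigma c=mc$, or equivalently $c^2=m^+c^+$. It is an
$\F_8^*$-torsor, and $N(c)=1$. Define
\begin{align*}
J_0&=1+c\tau,&\Phi_0&=1+\xi c\tau,\\
J_1&=1+wc\tau,&\Phi_1&=1+(\xi+w+m)c\tau,\\
J_2&=1+uc\tau,&\Phi_2&=1+\bigl(\xi c+c+\sigma(uc)\bigr)\tau,
\end{align*}
and extend these with period $3$. Expanding and using $uw^+=1$ gives
$J_2J_1J_0=1+t$. Since $1+t$ is central and not a zero divisor, the cyclic
permutations of this product also equal $1+t$. Next we check that
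$$
J_1\Phi_0=\Phi_1\,\sigma J_0\qquad\hbox{and}\qquad
J_0\Phi_2=\Phi_0\,\sigma J_2 .
$$
In both cases the coefficients of $1$ and $\tau$ visibly agree. Dividing
the coefficients of $\tau^2$ by $c^3$ gives the second and the first of
the identities \eqref{eq-identities}, respectively. The remaining
relation $J_2\Phi_1=\Phi_2\,\sigma J_1$ follows from these. For if we
multiply it by $J_0$ on the left and $\sigma J_0$ on the right, then both
sides become $(1+t)\Phi_0$.

Let $E_i$ be the pullback to $\P^1\times\widetilde S$ of the right
$\D$-module that equals $\F_8[\tau]$ away from $\infty$ and
$\tau^i\F_8[\tau^{-1}]$ away from $0$. The $J_i$ and $\Phi_i$ act by left
multiplication. Each $J_i$ has reduced norm $1+t$. The reduced norm of
$\Phi_0$ is $1+t/\theta$, and the relations just proved show that the same
holds for every $\Phi_i$. In particular all the leading coefficients are
invertible, so these maps are isomorphisms at $0$ and $\infty$. Elsewhere
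they are $3\times3$ matrices whose determinants have a single simple zero,
at $t=1$ or $t=\theta$. So we have a $\D$-elliptic sheaf.

We mark it by $e_0=1$ and $e_\infty=f$, where $f=y/c^+$. The condition on
$e_0$ holds because all the constant terms are $1$. The condition on
$e_\infty$ is $\xi c\,(\sigma f)^+=cf^+$, that is, $f^+=\xi f^2$. This is
equivalent to $m^{++}y^+=\xi y^2$. We have now defined a morphism
$\widetilde S\to M_\theta$.

This morphism is a monomorphism. To see this, suppose two $P$-points of
$\widetilde S$ give isomorphic marked sheaves. No shift of indices is
involved, because a shift changes the degree of $E_0$. On each $E_i$ the
isomorphism is left multiplication by a global section of
$\D\otimes P$, which is to say an element of $P\otimes\F_8$. It commutes
with the $J_i$, so this element is independent of $i$. It preserves
$e_0$, so this element is $1$. Therefore the two points have the same
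$J_0$, $J_1$ and $f$, and these determine $c$, $w$, $m$ and $y$.

Also, $\widetilde S$ is nonempty and of pure dimension~$2$. Indeed, it is
a finite \'etale cover of the locus $N(\xi)=1/\theta$ in the space of
pairs $(w,m)$. Writing $m_k=z_k/z_{k+1}$, the fiber of this locus over
any allowed $w$ is the part with $z_0z_1z_2\neq0$ of the plane cubic
$$
\theta\prod_k\bigl(z_k+w_k^3z_{k+1}+w_kz_{k+2}\bigr)=N(\delta)\,z_0z_1z_2 .
$$
This cubic contains no coordinate line. Since $M_\theta$ is a smooth
irreducible surface, it follows that $\widetilde S\to M_\theta$ is
birational.

It remains to identify the action of $H$. The element $(a,a^{-1})$ of
$H_7$ changes the marking to $(a,\,fa^{-1})$. Left multiplication by
$a^{-1}$ on every $E_i$ restores $e_0=1$. It replaces $c$ by
$a^{-1}ca^+=ca$, and the generator at $\infty$ by $fa^{-2}$. So $w$, $m$
and $y=c^+f$ are unchanged, and $H_7$ is the covering group of
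$\widetilde S\to S_\theta$. Finally, conjugation by $\tau$ carries each
$E_i$ isomorphically to its twist, and replaces every coefficient $p$ by
$p^+$. So $\langle(\tau,\tau)\rangle$ acts by the cyclic shifts.
\end{proof}

\section{Other local fields}
\label{sec-other-fields}

In this section we ask which other local fields $K$ uniformize a fake
projective plane. By this we mean that some cocompact lattice
$\G\sset\PGL_3(K)$ acts freely on $\Omega$, with $X_\G$ a fake plane.
Since a fake plane has $c_2=3$, lemma~\ref{lem-free} shows that this
forces
\begin{equation}
\label{eq-covolume}
(q-1)^2(q+1)\covol\G=3 .
\end{equation}
As in \cite{AK-densest}, a small covolume requires large finite
subgroups. In positive characteristic there are too few of them.

\begin{theorem}
\label{thm-positive-characteristic}
The only local field of positive characteristic that uniformizes a fake
projective plane is $\F_2((\pi))$.
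\end{theorem}

\begin{proof}
That this field works is theorem~\ref{thm-generic}. Now suppose $K$ has
characteristic $p>0$ and $\G$ is as above. We must show $q=2$.

By the arithmeticity theorem \cite{Margulis,Venkataramana}, $\G$ lies in
the group of rational points of an adjoint group of type $A_2$ over a
global function field. This group is anisotropic, since $\G$ is
cocompact. Hermitian forms in three variables over such fields are
isotropic, so the group is an inner or outer form attached to a cubic
division algebra $A$. Write $L$ for the center of $A$ and $\F_r$ for its
field of constants. In either case $K$ is a completion of $L$ that splits
$A$, and $\G\sset A^*/L^*$. Let $\Sigma$ be a vertex stabilizer in $\G$.
By \eqref{eq-covolume},
\begin{equation}
\label{eq-bound}
(q-1)^2(q+1)\leq3|\Sigma| .
\end{equation}
We will bound the Sylow subgroups of $\Sigma$.

Suppose $g\in A^*$ represents a nontrivial element of $\Sigma$ of order
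prime to~$3$. Then $g^3/\Nrd g$ is a root of unity, and it generates the
same group modulo scalars. So the cubic field $L(g)$ is $L\F_{r^3}$, and
the element lies in $\F_{r^3}^*/\F_r^*$. It is not elliptic, so
$\F_{r^3}\sset K$ and hence $q\geq r^3$. Now take $g$ to represent a
nontrivial central element of a Sylow $\ell$-subgroup, with $\ell\neq3$.
Representatives of the other elements commute with $g$ up to scalars.
These scalars have $\ell$-power order, and they are cube roots of unity
by consideration of reduced norms. So they are trivial, and the Sylow
subgroup lies in $\F_{r^3}^*/\F_r^*$. Therefore the prime-to-$3$ part of
$|\Sigma|$ is either $1$, or else divides $r^2+r+1$ with $q\geq r^3$. In
the latter case it is at most $q-1$, and $q\geq8$.

Next we consider the Sylow $3$-subgroup. Suppose $p=3$, and $g$
represents an element of order $3$. Then $g^3$ is an element of $L$ that
is not a cube in $L$. It is not a cube in $K$ either, because $K$ is
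separable over $L$. So $g$ is elliptic, which is impossible. Thus the
Sylow $3$-subgroup is trivial when $p=3$.

Suppose $p\neq3$. If $g$ represented an element of order $9$, then
$(\Nrd g)^3=\Nrd(g^3)=g^9$. So $g^3/\Nrd g$ would be a cube root of unity
in the cubic extension $L(g)$. It would then lie in $L$, and so would
$g^3$, a contradiction. So the Sylow $3$-subgroup has exponent at
most~$3$, and its nontrivial elements have reduced trace $0$. If $g_i$
are representatives for its elements, then the matrix
$\bigl(\Trd(g_ig_j^{-1})\bigr)$ is $3$ times the identity. So the $g_i$
are linearly independent in $A$, and there are at most $9$ of them.

If $\Sigma$ is not a $3$-group, then we have shown $|\Sigma|\leq9(q-1)$
and $q\geq8$, contradicting \eqref{eq-bound}. So $|\Sigma|\leq9$, and
\eqref{eq-bound} gives $q\leq3$. If $q=3$ then $\Sigma$ is trivial, and
\eqref{eq-bound} fails again.
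\end{proof}

In characteristic $0$ the answer follows quickly from the work of Prasad
and Yeung, together with the comparison of $p$-adic and complex
uniformization.

\begin{theorem}
\label{thm-characteristic-zero}
The fields $\Q_2$, $\Q_3$ and $\Q_5$ uniformize fake projective planes.
If $p>5$, then no finite extension of $\Q_p$ does.
\end{theorem}

\begin{proof}
The case of $\Q_2$ is Mumford's theorem. For $p=3$ or $5$, let $L$ be
$\Q(\sqrt{-2})$ or $\Q(\sqrt{-1})$ respectively, so that $p$ splits in
$L$. Let $G$ be the $\Q$-group $\SU_3$ of the standard Hermitian form
over $L$. Choose a coherent family of parahoric subgroups, special at $2$
and hyperspecial at the odd primes. Let $\G$ consist of the elements of
$G(\Q)$ that lie in them at all primes other than $p$. This is a
cocompact lattice in $\SL_3(\Q_p)$. The latter embeds in $\PGL_3(\Q_p)$,
since $\Q_p$ has no nontrivial cube root of unity.

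By strong approximation and Prasad's volume formula \cite{Prasad}, the
vertices of each type contribute
$$
\frac{|d_L|^{5/2}\,\zeta(2)\,L(3,\chi_L)}{16\,\pi^5}
$$
to the covolume. Here $d_L$ and $\chi_L$ are the discriminant and
quadratic character of $L$, and $\zeta$ and $\pi$ have their usual
analytic meanings. The values of $L(3,\chi_L)$ are $3\pi^3/(64\sqrt2)$ and
$\pi^3/32$, so the contributions are $1/16$ and $1/96$. Therefore
$\covol\G$ is $3/16$ or $3/96$, and \eqref{eq-covolume} holds in both
cases.

An elliptic element of $\G$ would have as an eigenvalue a root of unity
of degree $3$ over $L$. This root would generate a cyclotomic field of
degree $6$ containing $L$. But the imaginary quadratic subfields of such
fields are $\Q(\sqrt{-7})$ and $\Q(\sqrt{-3})$. So $\G$ acts freely on
$\Omega$, and $X_\G$ has $c_1^2=9$ and $c_2=3$. It also has $h^1(\O)=0$,
because this holds for a finite \'etale cover. So it is a fake plane.

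Now suppose a finite extension $K$ of $\Q_p$ uniformizes a fake plane
$X_\G$. By the arithmeticity theorem, $\G$ is commensurable with an
arithmetic subgroup of a unitary group. This group is defined over a
totally real field, is compact at all real places, and is split at a
place $v$ with completion $K$. Varshavsky's theorem \cite{Varshavsky}
applies to a sufficiently small congruence subgroup $\G'$. It says that
after a suitable identification of $\overline K$ with $\C$, the surface
$X_{\G'}$ is an arithmetic ball quotient for an inner form $G'$ that is
anisotropic at $v$. The surfaces $X_\G$ and $X_{\G'}$ have a common finite
\'etale cover. So $G'$ is the group defining the commensurability class
of the fundamental group of a complex fake plane. Prasad and Yeung show
that such a group can be anisotropic at a finite place only if that place
lies over $2$, $3$ or $5$; see \cite[theorem~4.4]{PY} and sections A.1
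and A.4 of the addendum. So $p\leq5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK-densest}
D. Allcock and F. Kato, The densest lattices in $\PGL_3(\Q_2)$,
{\it Adv. Math.} {\bf 242} (2013), 102--115.

\bibitem{AK-plane}
D. Allcock and F. Kato, A fake projective plane via $2$-adic
uniformization with torsion, {\it Tohoku Math. J.} {\bf 69} (2017),
221--237.

\bibitem{Berkovich}
V. Berkovich, Smooth $p$-adic analytic spaces are locally contractible,
{\it Invent. Math.} {\bf 137} (1999), 1--84.

\bibitem{Blum-Stuhler}
A. Blum and U. Stuhler, Drinfeld modules and elliptic sheaves, in
{\it Vector bundles on curves---new directions}, Lecture Notes in Math.
{\bf 1649}, Springer, 1997.

\bibitem{BK}
L. Borisov and J. Keum, Explicit equations of a fake projective plane,
{\it Duke Math. J.} {\bf 169} (2020), 1135--1162.

\bibitem{BM}
L. Borisov and N. Mann, Explicit equations of three pairs of fake
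projective planes, arXiv:2610.33823.

\bibitem{CMSZ}
D. Cartwright, A. Mantero, T. Steger and A. Zappa, Groups acting simply
transitively on the vertices of a building of type $\tilde A_2$, I and II,
{\it Geom. Dedicata} {\bf 47} (1993), 143--166 and 167--223.

\bibitem{CS-family}
D. Cartwright and T. Steger, A family of $\tilde A_n$-groups,
{\it Israel J. Math.} {\bf 103} (1998), 125--140.

\bibitem{CS-enumeration}
D. Cartwright and T. Steger, Enumeration of the 50 fake projective planes,
{\it C. R. Math. Acad. Sci. Paris} {\bf 348} (2010), 11--13.

\bibitem{Ishida}
M.-N. Ishida, An elliptic surface covered by Mumford's fake projective
plane, {\it Tohoku Math. J.} {\bf 40} (1988), 367--396.

\bibitem{IK}
M.-N. Ishida and F. Kato, The strong rigidity theorem for
non-archimedean uniformization, {\it Tohoku Math. J.} {\bf 50} (1998),
537--555.

\bibitem{Keum}
J. Keum, A fake projective plane with an order $7$ automorphism,
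{\it Topology} {\bf 45} (2006), 919--927.

\bibitem{Kurihara}
A. Kurihara, Construction of $p$-adic unit balls and the Hirzebruch
proportionality, {\it Amer. J. Math.} {\bf 102} (1980), 565--648.

\bibitem{LP}
T. Lam and P. Pylyavskyy, Total positivity in loop groups, I: whirls and
curls, {\it Adv. Math.} {\bf 230} (2012), 1222--1271.

\bibitem{LRS}
G. Laumon, M. Rapoport and U. Stuhler, $\D$-elliptic sheaves and the
Langlands correspondence, {\it Invent. Math.} {\bf 113} (1993), 217--338.

\bibitem{Margulis}
G. A. Margulis, {\it Discrete subgroups of semisimple Lie groups},
Springer, 1991.

\bibitem{Mumford}
D. Mumford, An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$,
{\it Amer. J. Math.} {\bf 101} (1979), 233--244.

\bibitem{Mustafin}
G. A. Mustafin, Nonarchimedean uniformization,
{\it Math. USSR Sbornik} {\bf 34} (1978), 187--214.

\bibitem{Prasad}
G. Prasad, Volumes of $S$-arithmetic quotients of semi-simple groups,
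{\it Publ. Math. IH\'ES} {\bf 69} (1989), 91--117.

\bibitem{PY}
G. Prasad and S.-K. Yeung, Fake projective planes, {\it Invent. Math.}
{\bf 168} (2007), 321--370; addendum, {\bf 182} (2010), 213--227.

\bibitem{Rungtanapirom}
N. Rungtanapirom, Quaternionic arithmetic lattices of rank $2$ and a fake
quadric in characteristic $2$, arXiv:1707.09925.

\bibitem{SV}
J. Stix and A. Vdovina, Simply transitive quaternionic lattices of rank
$2$ over $\F_q(t)$ and a non-classical fake quadric,
{\it Math. Proc. Cambridge Philos. Soc.} {\bf 163} (2017), 453--498.

\bibitem{Varshavsky}
Y. Varshavsky, $p$-adic uniformization of unitary Shimura varieties,
{\it Publ. Math. IH\'ES} {\bf 87} (1998), 57--119.

\bibitem{Venkataramana}
T. N. Venkataramana, On superrigidity and arithmeticity of lattices in
semisimple groups over local fields of arbitrary characteristic,
{\it Invent. Math.} {\bf 92} (1988), 255--306.

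\bibitem{Yau}
S.-T. Yau, Calabi's conjecture and some new results in algebraic
geometry, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 74} (1977), 1798--1799.

\end{thebibliography}

\end{document}
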